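\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathfrak F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Low-lying zeros and central values of zeta functions of monogenic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The family of monogenized number fields of degree $n$ is known to have Symplectic symmetry type for test functions with Fourier support of size about $1/(5n^3)$. We enlarge the support to $\frac{n+1}{6(n-1)}$ unconditionally. Under GRH we reach $\frac{n+1}{3(n-1)}$, for all joint moments of the zeros, and deduce that $\zeta_K(\frac12)\neq0$ for a positive proportion of the family when $3\le n\le18$. The main tool is a count of the ideals of $\Z[T]$ that have an arithmetic Cayley--Bacharach property.
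\end{abstract}

\section{Introduction}

Katz and Sarnak \cite{KS} predict that the low-lying zeros in a family of $L$-functions are distributed like the eigenvalues of a classical group. What one can deduce from a case of this prediction depends on the Fourier support allowed for the test functions. We study this support for the first family considered by Shankar, S\"odergren and Templier in \cite{SST}.

Fix $n\geq3$, and let $V$ be the space of polynomials $f=T^n+a_1T^{n-1}+\dots+a_n$, with discriminant $\Delta(f)$ and height $h(f)=\max_i|a_i|^{n(n-1)/i}$. Let $\FF(x)$ be the set of irreducible $f\in V(\Z)$ with $0\le a_1<n$ and $h(f)<x$ for which $\Z[T]/(f)$ is the ring of integers of $K_f=\Q[T]/(f)$. These polynomials represent the monogenized fields of degree $n$. Write $\E_x$ for the average over $\FF(x)$, and put $\cL=\E_x\log|\Delta(f)|$.

A \emph{test function} is an even real function $\phi$ whose Fourier transform $\widehat\phi(u)=\int\phi(y)e^{-2\pi iuy}dy$ is smooth and compactly supported. We set
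\[
D_f(\phi)=\sum_\gamma\phi\Bigl(\frac{\gamma\cL}{2\pi}\Bigr),
\]
where $\frac12+i\gamma$ runs over the nontrivial zeros of $L(s,\rho_{K_f})=\zeta_{K_f}(s)/\zeta(s)$. Poles, if there are any, are counted with negative multiplicity. The main theorem of \cite{SST} (Theorem 1.1, made quantitative in \S5.2 there) gives the Symplectic one-level density
\begin{equation}\label{density}
\lim_{x\to\infty}\E_xD_f(\phi)=\widehat\phi(0)-\tfrac12\phi(0)
\end{equation}
when $\widehat\phi$ is supported in $[-\alpha,\alpha]$ with $\alpha<2/(5n(n-1)(2n+1))$. We obtain a range that does not shrink to zero with $n$. Put
\[
\sigma_n=\frac{n+1}{3(n-1)}.
\]

\begin{theorem}\label{th:main}
For every $n\ge3$, the limit \eqref{density} holds unconditionally if $\widehat\phi$ is supported in $[-\alpha,\alpha]$ with
\[
\alpha<\frac{\sigma_n}2=\frac{n+1}{6(n-1)}.
\]
\end{theorem}

For $n=3,4,5$ the bounds $\frac1{105},\frac1{270},\frac1{550}$ thus become $\frac13,\frac5{18},\frac14$.

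By GRH we mean the Riemann hypothesis for Dedekind zeta functions. It doubles the range and gives all the higher moments. Let $Z(\phi)$ be the Gaussian process with mean $\widehat\phi(0)-\frac12\phi(0)$ and covariance
\[
C(\phi_1,\phi_2)=2\int_\R|u|\,\widehat\phi_1(u)\widehat\phi_2(u)\,du.
\]

\begin{theorem}\label{th:grh}
Assume GRH. Let $\phi_1,\dots,\phi_k$ be test functions with $\widehat\phi_i$ supported in $[-\alpha_i,\alpha_i]$ and $\alpha_1+\dots+\alpha_k<\sigma_n$. Then
\[
\lim_{x\to\infty}\E_x\prod_{i=1}^kD_f(\phi_i)=\E\prod_{i=1}^kZ(\phi_i).
\]
In particular \eqref{density} holds for $\alpha<\sigma_n$.
\end{theorem}

In this range the right-hand side is the moment predicted by the symplectic group; see Hughes--Rudnick \cite{HR}. The authors of \cite{SST} ask for a positive proportion of non-vanishing of $\zeta_K(\frac12)$ in families of $S_n$-fields, and note that their support is too small to give one. Theorem \ref{th:grh} answers this conditionally up to degree $18$.

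\begin{theorem}\label{th:nv}
Assume GRH.
\begin{itemize}
\item[\rm(i)] For every $n\geq3$ we have $\displaystyle\limsup_{x\to\infty}\E_x\operatorname*{ord}_{s=1/2}\zeta_{K_f}(s)\le\frac{5n-7}{2(n+1)}<\frac52$.
\item[\rm(ii)] For $3\le n\le18$, the $f\in\FF(x)$ with $\zeta_{K_f}(\frac12)\ne0$ have positive lower density. For $n\le10$ this lower density is at least $\frac{11-n}{4(n+1)}$.
\end{itemize}
\end{theorem}

All three results rest on an equidistribution estimate for traces of Frobenius. Throughout, we write
\[
H=x^{1/(n(n-1))},\qquad\nu=\tfrac12n(n+1),\qquad N=H^\nu,\qquad\tilde f(T)=H^{-n}f(HT),
\]
so that $x^{\sigma_n}=N^{2/3}$. Let $\tau_f(p)$ be one less than the number of distinct roots of $f$ in $\F_p$, and extend $\tau_f$ multiplicatively to squarefree integers.

\begin{theorem}\label{th:level}
Fix $W\in C_c^\infty(V(\R))$, a prime $\ell$, and $f_0\in V(\Z)$ irreducible modulo $\ell$. For $Q\le N^{2/3}$ we have unconditionally
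\[
\sum_{\substack{1<q\le Q,\ \ell\nmid q\\ q\ \mathrm{squarefree}}}\Bigl|\frac1N\sum_{f\equiv f_0\,(\mathrm{mod}\ \ell)}W(\tilde f)\tau_f(q)\Bigr|\ll_\epsilon N^\epsilon\bigl(Q^{1/3}+QN^{-1/3}\bigr).
\]
\end{theorem}

Here no coefficient of $f$ exceeds $O(H^n)$, while the modulus can be as large as $H^{n(n+1)/3}$.

We are not aware of an earlier improvement of the support for $\FF(x)$, or of a positive proportion of non-vanishing, even under GRH, in any of the $S_n$-families of \cite{SST} with $n\geq4$. More is known for cubic fields ordered by discriminant. Support $\frac25$ is obtained in \cite{SST2} for the fields in which a given prime is inert, and Ahlquist \cite{Ahl} obtains support $1$ and $75\%$ non-vanishing under GRH. Those proofs use Shintani zeta functions. We borrow from \cite{SST2} the use of an inert prime to exclude reducible polynomials, and GRH is also used to truncate the sieve in \cite{Ahl}. For $n=3$ our sums resemble those arising for the elliptic curves $y^2=f(T)$, where Heath-Brown \cite{HB} reached $\frac23=\sigma_3$ and Young \cite{Young} reached $\frac79$. We have not tried to adapt Young's method to that special case.

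The proof treats the polynomials vanishing at $r$ modulo $q$ as a lattice, namely the ideal $(q,T-r)$ of $\Z[T]$. Poisson summation disposes of this ideal unless it has a short dual vector that belongs to no larger ideal. This condition is an analogue of the Cayley--Bacharach property of a finite set of points in the plane, and the successive minima of the ideal play the role of the Hilbert function. We count ideals with given minima by means of the matrix of multiplication by $T$. We then show that the Cayley--Bacharach condition restricts the minima enough to make such ideals rare. The first step parallels the dimension count for strata of the Hilbert scheme \cite{Gotz}. The second is modelled on the work of Davis \cite{Davis} and Ellia--Peskine \cite{EP}. To impose maximality we use, as in \cite{SST}, the tail estimate of Bhargava--Shankar--Wang \cite{BSW}.

The usual deduction of non-vanishing from \eqref{density} needs support beyond $\frac25$, which we have for $n\le10$. In Section \ref{s:nv} we lower this threshold to $\frac12(\sqrt{33}-5)=0.3722\ldots$ by letting the test function depend on the field. This is related to the weighting of zeros by Dirichlet polynomials or central values in \cite{MO,Faz}. Since $\sigma_n\to\frac13$, we do not obtain a positive proportion for $n\geq19$.

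Section \ref{s:setup} contains the sieve and the explicit formula, and Section \ref{s:ideals} the count of ideals. Theorem \ref{th:level} is proved in Section \ref{s:equi}, and Theorems \ref{th:main} and \ref{th:grh} in Section \ref{s:zeros}.

\section{General setup}\label{s:setup}

We fix a small parameter $0<\eta\le\frac12$, put $M=H^{\eta/7}$, and take $H$ large. Implied constants may depend on all fixed data, except that those in $O(\eta)$ are independent of $\eta$.

For $g=\sum c_iT^i\in\R[T]$ let $\|g\|=\max_i|c_i|H^i$. Then $\|Tg\|=H\|g\|$, and $\|gg'\|\asymp\|g\|\|g'\|$ in bounded degree. A nonzero $g\in\Z[T]$ has $\|g\|\geq H^{\deg g}$. For a fixed constant $C_0$, which may be enlarged as needed, let
\[
\cB=\{f\in V(\Z):\|f\|\le C_0H^n\}.
\]
We have $|\cB|\asymp N$. The roots of any $f\in\cB$ are $O(H)$, so $O(NH^{-k(n-k)})$ elements of $\cB$ have a factor of degree $k$. Hence $O(N/H^2)$ of them are reducible.

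Write $|I|$ for the index of an ideal $I\subset\Z[T]$. For a maximal ideal $\fm$ put $u_\fm(f)=1_{f\in\fm}-1/|\fm|$. For every $f\in V(\Z)$ and every prime $p$,
\begin{equation}\label{um}
\tau_f(p)=\sum_{|\fm|=p}u_\fm(f),\qquad\sum_{|\fm|\in\{p,p^2\}}|u_\fm(f)|\le n+2.
\end{equation}

\subsection{The sieve to maximal polynomials}

It is advantageous to let $a_1$ vary. Let $\Omega$ be the set of translates $f(T+c)$ with $f\in\FF(x)$ and $c\in\{0,\dots,\lfloor H\rfloor-1\}$. We have $|\FF(x)|\asymp x^{(n+2)/(2n)}=N/H$ by \cite[\S5.2]{SST}, so $|\Omega|\asymp N$. Also $\Omega\subset\cB$. Translation does not change $K_f$, so we regard $\E_x$ from now on as the average over $\Omega$.

For squarefree $d$, let $\chi_d(f)$ be $1$ if for each $p\mid d$ there is a maximal ideal $\fm\ni p$ with $f\in\fm^2$, and $0$ otherwise. This function has period $d^2$. For irreducible $f$, Dedekind's criterion says that $\chi_d(f)=1$ exactly when $\Z[T]/(f)$ is nonmaximal at all $p\mid d$, and then $d^2\mid\Delta(f)$. We use the tail estimate
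\begin{equation}\label{tail}
\#\{f\in\cB:d^2\mid\Delta(f)\text{ for some squarefree }d>M\}\ll NH^\epsilon(M^{-1/2}+H^{-1/5}).
\end{equation}
This follows from the two parts of \cite[Theorem 1.5]{BSW}, applied with $M^{1/2}$, on factoring $d$ into its strongly and weakly divisible parts.

A \emph{weight} is a smooth function $W$ on $V(\R)$, supported in a fixed bounded set, whose derivatives of each order $j\geq0$ are $O_j(M^j)$. Thus $\widehat W(\xi)\ll_A(1+|\xi|/M)^{-A}$.

\begin{lemma}\label{l:sieve}
There is a weight $0\le W\le1$ such that the functions
\[
\Psi(f)=W(\tilde f)\sum_{d\le M}\mu(d)\chi_d(f),\qquad E=1_\Omega-\Psi
\]
are supported on $\cB$ and satisfy $\sum_f(|E(f)|+|E(f)|^2)\ll NM^{-1/3}$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of $f\in V(\R)$ such that $0\le a_1\le n$ and all coefficients of $f(T-a_1/n)$ lie in $[-1,1]$. It is the image of a box under a polynomial automorphism. Let $W$ be the mollification of $1_{\mathcal R}$ at scale $1/M$.

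For $f\in\cB$, the integer translate with $0\le a_1<n$ and the real translate with $a_1=0$ differ by a shift less than $1$. Their rescaled coefficients therefore differ by $O(1/H)$. So $W(\tilde f)$ is the indicator of the size conditions defining $\Omega$, unless $\tilde f$ is within $O(1/M)$ of $\partial\mathcal R$. This excludes $O(N/M)$ polynomials.

An irreducible $f$ that is neither excluded nor counted in \eqref{tail} has $E(f)=0$. Every irreducible $f$ has $E(f)\ll H^\epsilon$, by the divisor bound for $\Delta(f)$. The reducible $f$ contribute $O(M^2N/H^2)$.
\end{proof}

\subsection{The explicit formula}

For $f\in\Omega$ write $-L'/L(s,\rho_{K_f})=\sum_q\theta_f(q)\Lambda(q)q^{-s}$. Since $\Z[T]/(f)$ is maximal, $\theta_f(p^j)+1$ is the number of distinct roots of $f$ in $\F_{p^j}$. There are $(p^2-p)/2$ maximal ideals of index $p^2$, so
\begin{equation}\label{theta}
\theta_f(p)=\tau_f(p),\qquad\theta_f(p^2)-1=\tau_f(p)+2\sum_{|\fm|=p^2}u_\fm(f)-\frac1p.
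\end{equation}
Put $c_\phi(q)=\frac{2\log q}{\cL\sqrt q}\,\widehat\phi\bigl(\frac{\log q}{\cL}\bigr)\ll q^{-1/2}$, and
\[
Y_f(\phi)=\sum_{p>M}c_\phi(p)\tau_f(p),\qquad Y'_f(\phi)=\frac12\sum_{p>M}c_\phi(p^2)(\theta_f(p^2)-1).
\]

\begin{lemma}\label{l:explicit}
We have $\cL\sim\log x$, and for $f\in\Omega$,
\[
D_f(\phi)=\widehat\phi(0)-\tfrac12\phi(0)-Y_f(\phi)-Y'_f(\phi)+\mathcal E_f,
\]
where $\limsup_{x\to\infty}(\E_x|\mathcal E_f|^{2k})^{1/2k}=O_k(\eta)$ for every positive integer $k\le1/\eta$.
\end{lemma}

\begin{proof}
We have $\Delta(f)=x\Delta(\tilde f)$, and the hypersurface $\Delta=0$ has measure zero. So $\log|\Delta(f)|/\log x$ is bounded on $\Omega$ and tends to $1$ in probability. Subtracting the explicit formula for $\zeta$ from that for $\zeta_{K_f}$ gives
\[
D_f(\phi)=\widehat\phi(0)\frac{\log|\Delta(f)|}{\cL}-\sum_pc_\phi(p)\theta_f(p)-\frac12\sum_pc_\phi(p^2)\theta_f(p^2)+O(1/\cL);
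\]
see \cite[Proposition 2.1]{SST}. The prime number theorem gives $\sum_pc_\phi(p^2)\to\phi(0)$, and $\sum_{p\le M}|c_\phi(p^2)|=O(\eta)$.

It remains to treat $\sum_{p\le M}c_\phi(p)\tau_f(p)$. By positivity we may average its $2k$-th power over $\cB$. The expansion has at most $M^{2k}$ bounded terms, each of period at most $M^{2k}$. With an error $O(M^{4k}/H)=o(1)$ we may therefore treat the $\tau_f(p)$ as independent bounded variables of mean zero. The moment is then $\ll_k(\sum_{p\le M}c_\phi(p)^2)^k\ll\eta^{2k}$, uniformly in $\eta$.
\end{proof}

\section{Counting ideals of $\Z[T]$}\label{s:ideals}

We call $I\subset\Z[T]$ \emph{admissible} if $|I|\le N^{2/3}$ and $I$ is a nonempty product of maximal ideals lying over distinct primes $p$, each of index $p$ or $p^2$. All sums over $I$ are over admissible ideals. We put $u_I=\prod_{\fm\supset I}u_\fm$. By the Chinese remainder theorem $I$ contains a monic quadratic polynomial, so $1$ and $T$ generate the additive group $\Z[T]/I$.

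\subsection{Successive minima}

Let $I$ be admissible and write $|I|=H^e$, so that $e\le2\nu/3$. Let $I_j$ be the lattice of elements of $I$ of degree at most $j$. For real $t$ define
\[
B_t=\operatorname{span}_\Q\{g\in I:\|g\|\le H^t\},\qquad b(t)=\dim B_t,\qquad m(t)=b(t)-b(t-1).
\]
For $i\geq0$ let $\lambda_i$ be the least $t$ with $b(t)>i$. The elements of $B_t$ have degree at most $t$. On the other hand $I$ contains $|I|$ and $|I|T$, and for each $i\geq2$ a polynomial $T^i-cT-c'$ with $0\le c,c'<|I|$. Therefore
\begin{equation}\label{lambda}
i\le\lambda_i\le\max(i,e+1).
\end{equation}

Put $r=\nu+2$. Then $\lambda_i=i$ for $i\geq r-1$, and for $j\in\{r-1,r\}$ the successive minima of $I_j$ are $H^{\lambda_0},\dots,H^{\lambda_j}$. For $t\geq0$ define
\[
w(t)=\lfloor t\rfloor+1-b(t)=\#\{i:i\le t<\lambda_i\},\qquad e'=\int_0^nw(t)\,dt.
\]
Minkowski's second theorem for $I_r$ gives
\begin{equation}\label{mink}
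e'\le\int_0^\infty w(t)\,dt=\sum_i(\lambda_i-i)\le e.
\end{equation}

Write $y_+=\max(y,0)$. We have $\sum_i(n-\lambda_i)_+=\int_0^nb(t)\,dt=\nu-e'$. The successive minima of $I_{n-1}$ are at least $H^{\lambda_0},\dots,H^{\lambda_{n-1}}$, so this lattice has $O(H^{\nu-e'})$ vectors of norm $O(H^n)$. Each residue class modulo $I$ thus meets $\cB$ in $O(H^{\nu-e'})$ points. The sum of $|u_\fm|$ over $\Z[T]/\fm$ is less than $2$, and so
\begin{equation}\label{L1}
\sum_{f\in\cB}|u_I(f)|\ll NH^{-e'+\epsilon}.
\end{equation}

Two ideals are in the same \emph{class} if for every $i$ their values of $H^{\lambda_i}$ lie in the same dyadic interval. There are $O(H^\epsilon)$ classes, and $H^{e'}$ varies by a bounded factor within a class.

\begin{lemma}\label{l:count}
The class of $I$ contains $O(|I|H^{\mathcal M})$ ideals, where $\mathcal M=\int_0^\infty\binom{m(t)}2dt$.
\end{lemma}

\begin{proof}
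Let $J$ be in the class of $I$. Take a reduced basis $g_0,\dots,g_{r-1}$ of $J_{r-1}$ and adjoin $g_r=T^r-cT-c'$. We obtain a basis of $J_r$ with
\[
\|g_i\|\ll H^{\lambda_i}\quad(i\le r),\qquad\deg g_i<r\quad(i<r).
\]
These properties persist when each $g_j$ is replaced by $g_j+\sum_{i<j}c_{ij}g_i$ with integers $|c_{ij}|\le H^{\lambda_j-\lambda_i}$. So $J_r$ has at least $\prod_{i<j\le r}H^{\lambda_j-\lambda_i}$ such bases.

For each of them write
\begin{equation}\label{syz}
Tg_i=\sum_{j=0}^rA_{ij}g_j\qquad(0\le i<r),
\end{equation}
with $A_{ij}\in\Z$. Cramer's rule and Minkowski's second theorem give $A_{ij}\ll H^{1+\lambda_i-\lambda_j}$.

The matrix $A$ determines the basis up to sign. Indeed, \eqref{syz} is a linear system of rank $r$ over $\Q(T)$, since its first $r\times r$ minor is a characteristic polynomial. It therefore determines $(g_0,\dots,g_r)$ up to a factor in $\Q(T)^\times$. The $g_j$ have no common factor in $\Z[T]$, because their span contains a nonzero integer and a monic polynomial, so this factor is $\pm1$.

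Since $J_r$ generates $J$, the class has $O(H^X)$ members, where
\[
X=\sum_{i<r}\sum_{j\le r}(1+\lambda_i-\lambda_j)_+-\sum_{i<j\le r}(\lambda_j-\lambda_i).
\]
Extending the first sum to $i=r$ adds $\sum_{j\le r}(r+1-\lambda_j)=\binom{r+2}2-\sum_j(\lambda_j-j)$. In the extended sum, the terms with $j\le i$ total $\binom{r+2}2+\sum_{i<j\le r}(\lambda_j-\lambda_i)$. Hence
\[
X=\sum_j(\lambda_j-j)+\sum_{i<j}(1+\lambda_i-\lambda_j)_+.
\]
The first sum is at most $e$. The $(i,j)$ term of the second is the length of $[\lambda_i,\lambda_i+1)\cap[\lambda_j,\lambda_j+1)$. As $t$ lies in exactly $m(t)$ of the intervals $[\lambda_i,\lambda_i+1)$, the second sum equals $\mathcal M$.
\end{proof}

\subsection{The Cayley--Bacharach condition}

We call an admissible ideal $I$ \emph{exceptional} if there is a linear form $\xi$ on the real polynomials of degree less than $n$ such that
\begin{itemize}
\item[(a)] $|\xi(g)|<H^{\eta-n}\|g\|$ for all $g\neq0$;
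\item[(b)] $\xi(I_{n-1})\subset\Z$, but $\xi(J_{n-1})\not\subset\Z$ for every ideal $J\supsetneq I$, including $J=\Z[T]$.
\end{itemize}
Such a $\xi$ is nonzero and vanishes on $B_{n-\eta}$. Hence $\lambda_{n-1}>n-\eta$, and in view of \eqref{lambda},
\begin{equation}\label{exc}
w(t)\geq1\quad(n-1\le t\le n-\eta),\qquad|I|\geq H.
\end{equation}

\begin{lemma}\label{l:plateau}
Let $I$ be exceptional. If $\lambda_0+1\le t\le n-\eta$ and $m(t)=1$, then
\[
b(t)\le t-\lambda_0+1+O(1/\log H).
\]
\end{lemma}

\begin{proof}
We first note that if $U\subset\Q[T]$ has dimension $d\geq1$ and $\dim(U+TU)=d+1$, then $U$ is spanned by $g,Tg,\dots,T^{d-1}g$ for some $g$. For $d\geq2$ this follows by induction: the space $U'=\{v\in U:Tv\in U\}$ has dimension $d-1$, and $U'\subsetneq U'+TU'\subset U$ forces $U=U'+TU'$.

Now $B_{t-1}\ne0$ and $B_{t-1}\subsetneq B_{t-1}+TB_{t-1}\subset B_t$. Since $m(t)=1$, it follows that $B_t$ is spanned by $g,Tg,\dots,T^{b(t)-1}g$ with $g\in\Z[T]$ primitive and $b(t)\geq2$. In particular $\xi(g)=\xi(Tg)=0$. The ideal $J=I+(g)$ equals $I+\Z g+\Z Tg$, so $\xi(J_{n-1})\subset\Z$. By (b) we have $g\in I$, whence $\|g\|\geq H^{\lambda_0}$.

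Some element of $I$ of norm at most $H^t$ has the largest degree occurring in $B_t$. By Gauss's lemma it is $gg'$ with $g'\in\Z[T]$ of degree $b(t)-1$. Thus $H^t\gg\|g\|\|g'\|\geq H^{\lambda_0+b(t)-1}$.
\end{proof}

Let $\beta$ be the function on $[0,n]$ that is linear between consecutive integers and has $\beta(k)=k(n-k)$ for integers $k$. Let $s(\lambda)=\sum_{i\geq0}(\lambda-i)_+$, which interpolates $k(k+1)/2$ in the same way. For any admissible ideal, $s(\lambda_0)=\int_0^{\lambda_0}w\le e<s(n)$. Hence $\lambda_0<n$.

\begin{lemma}\label{l:hilbert}
If $I$ is exceptional, then
\[
\mathcal M\le e'-\min\bigl(2s(\lambda_0),\nu/3\bigr)+O(\eta).
\]
\end{lemma}

\begin{proof}
Fix $\vartheta\in[0,1-\eta]$ at distance at least $\eta$ from $\lambda_0+\Z$. For $j\geq0$ put $w_j=w(\vartheta+j)$ and $m_j=m(\vartheta+j)$. Then $w_j-w_{j-1}=1-m_j$, with $w_{-1}=0$. Let $k=\lceil\lambda_0-\vartheta\rceil\le n$. We have $m_j=0$ for $j<k$. For $j\geq k$ we have $m_j\geq1$, because $B_t\supset B_{t-1}+TB_{t-1}$. Thus $w_j=j+1$ for $j<k$, after which the sequence is non-increasing and eventually zero. In particular
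\[
\sum_{j\geq k}(m_j-1)=k.
\]
By \eqref{exc} we have $w_{n-1}\geq1$. So $k\geq1$, and $m_j\geq2$ for some $j\geq n$.

Suppose that $k<j<n$ and $m_j=1$. Since $\vartheta+k-\lambda_0\le1-\eta$, Lemma \ref{l:plateau} gives $m_k+\dots+m_j=b(\vartheta+j)\le j-k+1$. This forces $m_k=\dots=m_j=1$. Consequently there is an integer $0\le l\le n-k$ such that
\[
m_j=1\quad(k\le j<n-l),\qquad m_j\geq2\quad(n-l\le j<n).
\]
The numbers $m_j-1$ with $j\geq k$ form a partition of $k$ with at least $l+1$ nonzero parts. By convexity,
\[
\sum_j\binom{m_j}2\le l+\binom{k-l+1}2.
\]
We also have $w_j=k$ for $k\le j<n-l$, and $w_j\geq n-j$ for $n-l\le j<n$. Therefore
\[
\sum_{j<n}w_j\geq\binom{k+1}2+k(n-l-k)+\binom{l+1}2=k(n-k)+l+\binom{k-l+1}2.
\]
Combining the last two displays,
\begin{equation}\label{d1}
\sum_j\binom{m_j}2\le\sum_{j<n}w_j-k(n-k).
\end{equation}
If $k\geq n/2$, then $w_j\geq n-j$ for all $k\le j<n$, and so
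\begin{equation}\label{d2}
\sum_{j<n}w_j\geq\binom{k+1}2+\binom{n-k+1}2=\nu-k(n-k).
\end{equation}

We now integrate over $\vartheta\in[0,1]$. All the terms are bounded in terms of $n$, and the excluded $\vartheta$ have measure at most $3\eta$. From \eqref{d1} we get $\mathcal M\le e'-\beta(\lambda_0)+O(\eta)$. If $\lambda_0\geq\lceil n/2\rceil$, then \eqref{d2} and \eqref{mink} give $\beta(\lambda_0)\geq\nu-e'-O(\eta)\geq\nu/3-O(\eta)$.

It remains to check that $\beta\geq\min(2s,\nu/3)$ on $[0,k_0+1]$, where $k_0=\lceil n/2\rceil-1$. On $[0,k_0]$ we have $\beta\geq2s$, since this holds at the integers. On $[k_0,k_0+1]$ we have $\beta\geq k_0(n-k_0)$. This is $(n^2-1)/4$ or $(n^2-4)/4$ according as $n$ is odd or even, and it is at least $\nu/3$ unless $n=4$. For $n=4$ and $0\le y\le1$ we have $\beta(1+y)=3+y\geq\min(2+4y,\frac{10}3)$, as required.
\end{proof}

\subsection{Counting results}

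For $G>0$ we call $I$ \emph{$G$-special} if $H^{s(\lambda_0)}\le G$. These are the ideals that contain a very small polynomial. They contain many reducible $f$ but few irreducible ones.

\begin{lemma}\label{l:special}
If $f\in\cB$ is irreducible, then $\sum_{I\ G\text{-special}}|u_I(f)|\ll GH^\epsilon$.
\end{lemma}

\begin{proof}
For $0\le\lambda\le n$ there are $O(H^{s(\lambda)})$ integer polynomials of norm at most $H^\lambda$. The shortest nonzero vectors of the $G$-special ideals therefore belong to a set of $O(G)$ polynomials $g$, each of norm less than $H^n$ and hence of degree less than $n$.

Fix such a $g$. The resultant $R$ of $f$ and $g$ is nonzero and of size $H^{O(1)}$. If $p\nmid R$, then fewer than $n$ maximal ideals over $p$ contain $g$, and none of them contains $f$. Using \eqref{um} for $p\mid R$, we find
\[
\sum_{I\ni g}|u_I(f)|\le\prod_{p\mid R}(n+3)\prod_{p\le N}\Bigl(1+\frac np\Bigr)\ll H^\epsilon.\qedhere
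\]
\end{proof}

\begin{proposition}\label{p:count}
For $G>0$ and $Q\le N^{2/3}$,
\[
\sum_{\substack{|I|\le Q,\ I\text{ exceptional}\\ I\text{ not }G\text{-special}}}\ \sum_{f\in\cB}|u_I(f)|\ll NQH^{O(\eta)}\bigl(G^{-2}+N^{-1/3}\bigr).
\]
\end{proposition}

\begin{proof}
Let $I$ occur in the sum. By Lemma \ref{l:count} and \eqref{L1}, its class contributes $\ll NQH^{\mathcal M-e'+\epsilon}$. By Lemma \ref{l:hilbert}, $H^{\mathcal M-e'}\le H^{O(\eta)}(G^{-2}+N^{-1/3})$. Now sum over the $O(H^\epsilon)$ classes, with $\epsilon=\eta$.
\end{proof}

Taking $G=Q^{1/3}$ in Lemma \ref{l:special} and Proposition \ref{p:count}, we obtain
\begin{equation}\label{allexc}
\sum_{\substack{|I|\le Q\\ I\text{ exceptional}}}\ \sum_{\substack{f\in\cB\\ \text{irreducible}}}|u_I(f)|\ll NH^{O(\eta)}\bigl(Q^{1/3}+QN^{-1/3}\bigr).
\end{equation}
Exceptional ideals have $|I|\geq H$. A dyadic decomposition therefore gives, for $0<\delta\le\frac13$,
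\begin{equation}\label{weighted}
\sum_{\substack{|I|\le N^{2/3}H^{-\delta}\\ I\text{ exceptional}}}|I|^{-1/2}\sum_{\substack{f\in\cB\\ \text{irreducible}}}|u_I(f)|\ll NH^{-\delta/2+O(\eta)}.
\end{equation}

\section{Equidistribution of traces of Frobenius}\label{s:equi}

\begin{lemma}\label{l:poisson}
Let $W$ be a weight, and let $\chi$ be a function on $V(\Z)$ with $|\chi|\le1$ and period $\ell\le M^3$. If $I$ is admissible and not exceptional, and $(|I|,\ell)=1$, then
\[
\sum_{f\in V(\Z)}W(\tilde f)\chi(f)u_I(f)\ll_AH^{-A}.
\]
\end{lemma}

\begin{proof}
Call an additive character of $\Z[T]/I$ primitive if it is nontrivial on every nonzero ideal of this product of fields. Then $u_I=|I|^{-1}\sum\psi$, summed over the primitive $\psi$. Fix such a $\psi$ and a residue class $f=f_1+\ell g$, where $\deg g<n$. By Poisson summation,
\[
\Bigl|\sum_{f\equiv f_1\,(\mathrm{mod}\ \ell)}W(\tilde f)\psi(f)\Bigr|\le\frac N{\ell^n}\sum_\xi|\widehat W(-\xi^*)|,\qquad\xi^*=\bigl(H^i\xi(T^{n-i})/\ell\bigr)_{1\le i\le n}.
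\]
Here $\xi$ runs over the real linear forms such that $\exp(2\pi i\xi(g))=\psi(\ell g)$ for all integral $g$ of degree less than $n$.

The character $g\mapsto\psi(\ell g)$ is primitive, and $J_{n-1}$ surjects onto $J/I$ for every ideal $J\supset I$. So each $\xi$ satisfies (b), and must violate (a). This means that the $L^1$-norm of $\xi^*$ is at least $H^\eta/\ell\geq M^4$. The points $\xi^*$ are at mutual distance at least $1$, and the decay of $\widehat W$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:level}]
For squarefree $q>1$ we have $\tau_f(q)=\sum_{|I|=q}u_I(f)$. The ideals that are not exceptional are negligible by Lemma \ref{l:poisson}. Every $f\equiv f_0\pmod\ell$ is irreducible, so \eqref{allexc} bounds the others. Take $\eta$ small in terms of $\epsilon$.
\end{proof}

The next mean square estimate replaces GRH in the proof of Theorem \ref{th:main}. Its statement does not involve $\eta$.

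\begin{proposition}\label{p:ls}
Let $P\le N^{1/3}$ and $0<G\le P^{1/2}$. Let $\mathcal S$ be a set of ideals of prime index in $(P/2,P]$, none of them $G$-special, and let $c(\fm)\ll P^{-1/2}$ be real. Then
\[
\sum_{f\in\cB}\Bigl|\sum_{\fm\in\mathcal S}c(\fm)u_\fm(f)\Bigr|^2\ll NH^\epsilon PG^{-2}.
\]
\end{proposition}

\begin{proof}
Majorize $1_\cB$ by $W_0(\tilde f)$ with a fixed nonnegative $W_0\in C_c^\infty(V(\R))$, and expand the square. The pairs $\fm,\fm'$ of equal index contribute $O(N)$, by \eqref{um}. For the other pairs $u_\fm u_{\fm'}=u_I$, where $I=\fm\fm'$ is admissible and $|I|\le P^2$. This ideal arises from two ordered pairs, and it is not $G$-special because $I\subset\fm$.

Apply Lemma \ref{l:poisson} and Proposition \ref{p:count}, with a larger $C_0$ and with a value of $\eta$ that is small in terms of $\epsilon$. These pairs contribute
\[
\ll P^{-1}\cdot NP^2H^\epsilon(G^{-2}+N^{-1/3})\ll NH^\epsilon PG^{-2}.\qedhere
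\]
\end{proof}

\section{The distribution of low-lying zeros}\label{s:zeros}

\subsection{The $1$-level density}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{l:explicit}, it suffices to prove that $\sum_{f\in\Omega}(Y_f(\phi)+Y_f'(\phi))=o(N)$ for each sufficiently small $\eta$. By \eqref{um} and \eqref{theta},
\[
Y_f(\phi)+Y'_f(\phi)=\sum_\fm c(\fm)u_\fm(f)+o(1),\qquad c(\fm)\ll|\fm|^{-1/2}.
\]
Here $\fm$ has index $p$ or $p^2$ with $p>M$, and $|\fm|\le\exp(\alpha\cL)\le N^{1/3}$. The exceptional $\fm$ contribute $o(N)$ by \eqref{weighted} with $\delta=\frac13$, and we discard them.

Let $F$ be any subsum of what remains. Lemma \ref{l:poisson}, applied to $\chi_d$ for each $d\le M$, gives $\sum_f\Psi(f)F(f)\ll1$. Hence
\begin{equation}\label{EF}
\sum_{f\in\Omega}F(f)=\sum_{f\in\cB}E(f)F(f)+O(1).
\end{equation}

First let $F$ consist of the terms with $|\fm|=p^2$. Then $F\ll\log H$ by \eqref{um}, so \eqref{EF} is $o(N)$ by Lemma \ref{l:sieve}.

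Divide the terms of prime index into $O(\log H)$ ranges $(P/2,P]$ with $P\le N^{1/3}$. In each range put $G=P^{1/2}M^{-1/12}$. By Lemma \ref{l:special}, the $G$-special ideals contribute $\ll NM^{-1/12}H^\epsilon$ to the sum over $\Omega$. Let $F$ consist of the other terms in the range. By Cauchy--Schwarz, Lemma \ref{l:sieve} and Proposition \ref{p:ls}, the right-hand side of \eqref{EF} is
\[
\ll(NM^{-1/3})^{1/2}(NM^{1/6}H^\epsilon)^{1/2}\le NM^{-1/12}H^\epsilon.
\]
Taking $\epsilon<\eta/84$ and summing over $P$ gives $o(N)$.
\end{proof}

\subsection{Higher moments}

We assume GRH for the rest of the paper. The zeros of $\zeta(s)$ then contribute $o(1)$ to $\sum\phi(\gamma\cL/2\pi)$. So we may, and do, take the sum $D_f(\phi)$ over the nontrivial zeros of $\zeta_{K_f}$.

Let $f\in\cB$ be irreducible with Galois group $\Gamma\subset S_n$, and let $\psi$ be a fixed class function on $S_n$. The splitting field of $f$ has discriminant $x^{O(1)}$, so the conditional Chebotarev theorem \cite{LO} gives
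\begin{equation}\label{cheb}
\sum_{p\le z,\ p\nmid\Delta(f)}\psi(\mathrm{Frob}_p)\log p=\frac z{|\Gamma|}\sum_{g\in\Gamma}\psi(g)+O\bigl(z^{1/2}\log^2(xz)\bigr).
\end{equation}
Let $\phi_1,\dots,\phi_k$ be as in Theorem \ref{th:grh}. For nonempty $B\subset\{1,\dots,k\}$ put
\[
S_B(f)=\sum_{p>M}\tau_f(p)^{|B|}\prod_{i\in B}c_{\phi_i}(p).
\]
Let $\rho$ be the standard representation of $S_n$. The function $\operatorname{tr}\rho(g)$ has mean zero on every transitive subgroup, while $(\operatorname{tr}\rho(g))^2$ and $\operatorname{tr}\rho(g^2)$ have mean $1$ on $S_n$. Only $O(1)$ primes $p>M$ divide $\Delta(f)$. Partial summation in \eqref{cheb} and trivial estimates therefore give, uniformly for irreducible $f\in\cB$:
\begin{itemize}
\item[(A)] $S_{\{i\}}=Y_f(\phi_i)\ll\cL^3$; \ $S_{\{i,j\}}\ll1$ and $Y_f'(\phi_i)\ll1$; \ $S_B=o(1)$ if $|B|\geq3$.
\item[(B)] If $\Gamma=S_n$, then $S_{\{i,j\}}=C(\phi_i,\phi_j)+o(1)$ and $Y'_f(\phi_i)=o(1)$.
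\end{itemize}
By Hilbert irreducibility, $\Gamma=S_n$ for all but $o(N)$ of the $f\in\cB$.

M\"obius inversion over the set partitions $\pi$ of $\{1,\dots,k\}$ gives
\begin{equation}\label{U}
U(f):=\sum_{\substack{p_1,\dots,p_k>M\\ \text{distinct}}}\prod_{i=1}^kc_{\phi_i}(p_i)\tau_f(p_i)=\sum_\pi\prod_{B\in\pi}(-1)^{|B|-1}(|B|-1)!\,S_B(f).
\end{equation}

\begin{lemma}\label{l:U}
If $\eta$ is sufficiently small, then $\E_xU(f)\to0$.
\end{lemma}

\begin{proof}
Put $y=\frac12\log M$. Let $\chi^*$ be the indicator of the $f$ that are irreducible modulo at least one prime up to $y$. Its period is at most $4^y\le M$. Modulo any prime, a proportion at least $1/(2n)$ of the monic polynomials of degree $n$ are irreducible. So the number of $f\in\cB$ with $\chi^*(f)=0$ is $O_A(N\cL^{-A})$ for every $A$.

By (A) we have $U(f)\ll\cL^{3k}$ for irreducible $f\in\cB$. Both $1_\Omega$ and $\chi^*$ are supported on irreducible polynomials. Hence, by Lemma \ref{l:sieve},
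\[
\sum_{f\in\Omega}U(f)=\sum_{f\in\Omega}\chi^*(f)U(f)+o(N)=\sum_f\Psi(f)\chi^*(f)U(f)+o(N).
\]
Since $\sum\alpha_i<\sigma_n$, there is $\delta\in(0,\frac13]$, independent of $\eta$, such that $U=\sum_Ic(I)u_I$ with $|I|\le N^{2/3}H^{-\delta}$ and $c(I)\ll|I|^{-1/2}$. All prime factors of $|I|$ exceed $M$. The ideals that are not exceptional are negligible, by Lemma \ref{l:poisson} applied to $\chi^*\chi_d$. By \eqref{weighted}, the exceptional ones contribute $\ll MNH^{-\delta/2+O(\eta)}=o(N)$.
\end{proof}

\begin{lemma}\label{l:bounded}
For every test function $\phi$ and every $k\geq1$, we have $\E_xD_f(\phi)^{2k}\ll1$.
\end{lemma}

\begin{proof}
Suppose first that $\widehat\phi$ is supported in $|u|<\sigma_n/(2k)$, and fix a small $\eta$. For $2j\le2k$ copies of $\phi$, the identity \eqref{U} and (A) give $U=Y_f(\phi)^{2j}+O(1+Y_f(\phi)^{2j-2})$. Lemma \ref{l:U} and induction on $j$ show that $\E_xY_f(\phi)^{2k}\ll1$. The claim follows from Lemma \ref{l:explicit}.

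In general, take a test function $\phi_0\geq0$ with support as above and with $\phi_0\geq1$ on $[-1,1]$. Then
\[
\phi^*(y)=\sum_{j\in\Z}\phi_0(y-j)\sup_{|z-j|\le1}|\phi(z)|
\]
is a test function whose Fourier support lies in that of $\phi_0$, and $|\phi|\le\phi^*$. Since all $\gamma$ are real, $|D_f(\phi)|\le D_f(\phi^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:grh}]
Fix a small $\eta$. By Lemmas \ref{l:explicit} and \ref{l:bounded}, the $Y_f(\phi_i)$ have bounded $2k$-th moments. Average \eqref{U}, using (A), (B), Lemma \ref{l:U} and H\"older's inequality. This gives
\[
\sum_\pi\ \prod_{\{i,j\}\in\pi}\bigl(-C(\phi_i,\phi_j)\bigr)\ \E_x\prod_{\{i\}\in\pi}Y_f(\phi_i)\longrightarrow0,
\]
where $\pi$ now runs over the partitions into singletons and pairs. The same holds for each nonempty subset of the $\phi_i$. The moments of a centered Gaussian vector of covariance $C$ satisfy these relations exactly, since Wick products have mean zero. By induction on the number of factors, the mixed moments of the $Y_f(\phi_i)$ converge to the Gaussian ones.

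By Lemmas \ref{l:explicit} and \ref{l:bounded}, (A), (B) and H\"older's inequality, we conclude that
\[
\limsup_{x\to\infty}\Bigl|\E_x\prod_iD_f(\phi_i)-\E\prod_iZ(\phi_i)\Bigr|=O(\eta).
\]
Now let $\eta\to0$.
\end{proof}

\section{Non-vanishing at the central point}\label{s:nv}

We prove Theorem \ref{th:nv}. By the functional equation, $\zeta_{K_f}$ vanishes to even order at $\frac12$.

\subsection{A fixed test function}

If $\phi\geq0$ and $\phi(0)=1$, the order of vanishing is at most $D_f(\phi)$. Take $\phi=\psi^2$, where $\widehat\psi$ is supported in $(-\sigma_n/2,\sigma_n/2)$, has integral $1$, and is close in $L^2$ to the constant $1/\sigma_n$ there. Theorem \ref{th:grh} bounds the average order by
\[
\frac1{\sigma_n}-\frac12=\frac{5n-7}{2(n+1)}.
\]
This is (i). The upper density of vanishing is at most half of this number, which gives the bound $\frac{11-n}{4(n+1)}$ in (ii).

\subsection{A test function depending on the field}

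Let $n\le18$. Then $\sigma_n\geq\frac{19}{51}$, and $19^2+5\cdot19\cdot51-2\cdot51^2=4>0$. So we may fix $0<\sigma<\sigma_n$ with
\begin{equation}\label{threshold}
\frac1\sigma-\frac\sigma2-\frac52<0.
\end{equation}
We shall construct a polynomial in the $D_f(\phi)$ that has negative mean, but is nonnegative whenever $\zeta_{K_f}(\frac12)=0$.

We first compute in the Gaussian model. With $\mathbf B$ a standard Brownian motion, we can realize $Z$ as
\[
Z(\phi)=\widehat\phi(0)-\tfrac12\phi(0)-2\int_0^\infty\widehat\phi(u)\sqrt u\,d\mathbf B(u).
\]
This makes sense whenever $\widehat\phi$ is continuous and compactly supported. Let $J$ be a large integer and $\omega=\sigma/(2J)$. Let $e_j=\omega^{-1/2}1_{[(j-1)\omega,j\omega]}$, so that the $X_j=\int e_j\,d\mathbf B$ are independent standard Gaussians. Define $A_d$ by the formal series
\[
A(z)=\sum_{d\geq0}A_dz^d=\exp\sum_{j\geq1}\Bigl(\frac{\sigma X_jz^j}{\sqrt j}-\frac{\sigma^2z^{2j}}{2j}\Bigr).
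\]
Thus $A_d$ is a polynomial whose monomials $X_{j_1}\cdots X_{j_l}$ satisfy $j_1+\dots+j_l\le d$. We have
\[
\E A(z)A(z')=(1-zz')^{-\sigma^2},\qquad\E X_jA(z)A(z')=\frac{\sigma(z^j+z'^j)}{\sqrt j}(1-zz')^{-\sigma^2}.
\]
Write $(1-z)^{-\sigma^2}=\sum v_dz^d$. It follows that the $A_d$ are orthogonal with $\E A_d^2=v_d$. Moreover, for $d\geq d'$, the expectation $\E X_jA_dA_{d'}$ equals $\sigma v_{d'}/\sqrt j$ if $j=d-d'$, and vanishes otherwise.

For $0\le d<J$ let $\widehat\psi_d$ be the indicator of $|u|\le(J-d)\omega$, and set
\begin{equation}\label{Phi}
\Phi=\sum_{0\le d,d'<J}A_dA_{d'}\bigl(Z(\psi_d\psi_{d'})-2\psi_d(0)\psi_{d'}(0)\bigr).
\end{equation}
Put $\Sigma_i=\sum_{d<J}v_d(J-d)^i$. We have $\widehat{\psi_d^2}(0)=\psi_d(0)=2(J-d)\omega$. So the nonrandom part of the bracket contributes $2\omega\Sigma_1-10\omega^2\Sigma_2$ to $\E\Phi$.

For $j=d-d'>0$, the function $\widehat{\psi_d\psi_{d'}}$ equals $2(J-d)\omega$ on $[0,j\omega]$. Therefore
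\[
\int_0^\infty\widehat{\psi_d\psi_{d'}}(u)\sqrt u\,e_j(u)\,du=2(J-d)\omega^2\sqrt j\,\bigl(1+O(1/j)\bigr).
\]
The component of the stochastic integral orthogonal to all the $X_j$ is centered and independent of them. The random part of the bracket thus contributes
\[
-8\sigma\omega^2\sum_{d'<d<J}v_{d'}(J-d)\Bigl(1+O\Bigl(\frac1{d-d'}\Bigr)\Bigr)=-4\sigma\omega^2\Sigma_2+O(\omega^2\Sigma_1\log J).
\]
From $v_d\sim d^{\sigma^2-1}/\Gamma(\sigma^2)$ we get $\Sigma_i\sim i!\,J^{i+\sigma^2}/\Gamma(i+1+\sigma^2)$. Hence $\Sigma_1/\Sigma_2\sim(2+\sigma^2)\omega/\sigma$, and
\[
\E\Phi=4\omega^2\Sigma_2\Bigl(\frac{2+\sigma^2}{2\sigma}-\frac52-\sigma+o(1)\Bigr)\qquad(J\to\infty).
\]
By \eqref{threshold} we can fix $J$ with $\E\Phi<0$.

Next replace each $\widehat\psi_d$ by a smooth even function supported in the same interval, and each $e_j$ with $j<J$ by a smooth function supported in $((j-1)\omega,j\omega)$. If these are close enough to the originals in $L^2$, we still have $\E\Phi<0$. Indeed, $\E\Phi$ is a polynomial in finitely many means and covariances, and these vary continuously. We now have
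\[
X_j=-\tfrac12\phi_j(0)-Z(\phi_j),\qquad\widehat\phi_j(u)=\frac{e_j(|u|)}{2\sqrt{|u|}},
\]
where $\phi_j$ is a test function with Fourier support in $[-j\omega,j\omega]$. So $\Phi$ is a polynomial in finitely many $Z(\phi)$. In each monomial of the $(d,d')$ term of \eqref{Phi}, the supports add up to at most
\[
d\omega+d'\omega+(J-d)\omega+(J-d')\omega=\sigma<\sigma_n.
\]

Let $\Phi(f)$ and $A_d(f)$ be obtained by substituting $D_f$ for $Z$. Theorem \ref{th:grh} gives $\E_x\Phi(f)\to\E\Phi<0$, and Lemma \ref{l:bounded} gives $\E_x\Phi(f)^2\ll1$. By Cauchy--Schwarz, the $f$ with $\Phi(f)<0$ have positive lower density.

Finally, in terms of the real function $\psi_f=\sum_{d<J}A_d(f)\psi_d$ we have
\[
\Phi(f)=\sum_\gamma\psi_f\Bigl(\frac{\gamma\cL}{2\pi}\Bigr)^2-2\psi_f(0)^2.
\]
If $\zeta_{K_f}(\frac12)=0$, then $\gamma=0$ occurs at least twice, and $\Phi(f)\geq0$. So $\zeta_{K_f}(\frac12)\ne0$ whenever $\Phi(f)<0$. This completes the proof of Theorem \ref{th:nv}. \qed

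\end{document}
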